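\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\OO{\mathcal O}
\newcommand\FF{\mathcal F}
\newcommand\MM{\mathcal M}
\newcommand\fa{\mathfrak a}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

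\title{On moduli of foliations by curves in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spicer, Svaldi and Velazquez proved that stable foliated surfaces form a Deligne--Mumford stack in which one-parameter families with normal generic fibre have limits. We prove the same statement for rank one foliations on semi-log canonical varieties of every dimension. We also prove stable reduction over a base of any dimension. It follows that each irreducible component of the moduli stack containing a normal variety is proper, and we show that its coarse moduli space is projective. The main step is the construction of log canonical models of algebraic vector fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{SSV}, Spicer, Svaldi and Velazquez introduced the moduli functor $\MM^{d,r}$ of stable triples $(X,\Delta,\FF)$, where $X$ has dimension $d$ and $\FF$ is an integrable distribution of rank $r$. Stability means, roughly, that $(X,\Delta)$ and $\FF$ are semi-log canonical and that $K_\FF+\epsilon(K_X+\Delta)$ is ample for all small $\epsilon>0$. Their first main theorem says that $\MM^{2,1}$ is a Deligne--Mumford stack locally of finite type, and that it satisfies the valuative criterion of properness for families with normal generic fibre over DVRs essentially of finite type. We remove the restriction on the dimension.

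\begin{theorem}[= Theorem \ref{thm:stack}]\label{intro:stack}
For every $d\ge1$, $\MM^{d,1}$ is a separated Deligne--Mumford stack locally of finite type over $\CC$. It satisfies the valuative criterion of properness for families with normal generic fibre over any DVR containing $\CC$.
\end{theorem}

The normality hypothesis cannot be dropped, by \cite[Example 11.6]{SSV}. The valuative criterion alone does not give a compact moduli space, because the limits could form an unbounded family. Boundedness of the limits and projectivity are left as questions in \cite{SSV}. Our second theorem gives both for the closure of the normal locus.

\begin{theorem}[= Theorem \ref{thm:proj}]\label{intro:proj}
Let $\mathcal Z\subset\MM^{d,1}$ be the reduced closure of finitely many points, not necessarily closed, whose underlying varieties are normal. Then $\mathcal Z$ is proper over $\CC$ and its coarse moduli space is projective.
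\end{theorem}

This applies to every irreducible component of $\MM^{d,1}$ that contains a normal variety. For instance, it gives a projective modular compactification of the space of log canonical foliations by curves of any degree $\ge2$ on $\PP^d$. In terms of numerical invariants we obtain the following.

\begin{corollary}[= Corollary \ref{cor:num}]\label{intro:num}
Fix $d,N,v$. Consider the stable triples such that $X$ is normal, $NK_\FF$ and $N(K_X+\Delta)$ are Cartier, and $\vol(K_X+\Delta+(2d+1)NK_\FF)=v$. Their closure in $\MM^{d,1}$ is proper and has a projective coarse moduli space.
\end{corollary}

If $d=2$, or if $(X,\Delta)$ is klt, the condition on the index of $K_X+\Delta$ may be omitted. That index is then bounded by the other data, by \cite[\S3]{SSV} and \cite{Bir21b} respectively.

\subsection{Stable reduction}
Properness is deduced from the next statement.

\begin{theorem}[= Theorem \ref{thm:red}]
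A stable family of rank one with normal generic fibre, defined over a dense open subset of a projective variety $T$, extends to a stable family over an alteration of $T$.
\end{theorem}

The proof in \cite{SSV}, where $d=2$ and $T$ is a curve, uses reduction of singularities and the Minimal Model Program (MMP) for rank one foliations on threefolds \cite{Pan06,MP13,CS25}. The MMP is available in every dimension for log canonical foliations on smooth orbifolds, by McQuillan \cite{McQ05}. The obstacle is to reach a log canonical model in the first place. The recent reduction theorem of Belotto da Silva and Spicer \cite[Theorem 1.4]{BS26} applies to foliations pulled back from dimension at most three, or from a foliation which is already log canonical. We need the general case, and prove it as Theorem \ref{thm:lc}.

\subsection{What is not proved}
We do not treat foliations of rank $r\ge2$. For $d\ge3$ we also do not show that the whole of $\MM^{d,1}_{N,v}$, where only the volume and the index of $K_\FF$ are fixed, is of finite type. For $d=2$ this is \cite[Theorem 1.2]{SSV}.

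\subsection{Structure and sketch of proof}
Section \ref{s:def} compares the singularities of a family with those of its fibres. Section \ref{s:lc} constructs log canonical models. We measure the failure of log canonicity by the largest $s$ for which $K_X+sK_\FF$ is log canonical. This is a form of the interpolated threshold from the theory of adjoint foliated structures \cite{SS23,CHL+}, for which McKernan conjectured the ascending chain condition (ACC).

We first move valuations along the formal flow of the vector field, in the manner of Dwork's generic discs. This identifies $s$ with the log canonical threshold of a graded sequence of ideals. By Xu's theorem \cite{Xu20} it is computed by a divisor, and extracting finitely many such divisors increases $s$. We then degenerate to cones, as in \cite{LX20}, and use Birkar's boundedness theorems to show that a fixed increasing function of $s$ is an ordinary log canonical threshold. The process therefore stops, by \cite{HMX14}.

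Sections \ref{s:open}--\ref{s:stack} follow the plan of \cite{SSV}, with the results of \cite{AK00,LX23} used to handle a base of any dimension. Projectivity is proved by Koll\'ar's method \cite{Kol90,KP17,Fuj18}, with one additional quotient bundle that records the foliation.

\section{Preliminaries}

We work over $\CC$, and varieties are quasi-projective. We use the terminology of \cite{SSV,Kol23}, and abbreviate (semi-)log canonical to (s)lc. Valuations are real and trivial on $\CC$ unless stated otherwise, and a prime divisor is identified with its valuation. The log discrepancy of a valuation $w$ is denoted by $A_{X,B}(w)$, see \cite{JM12}.

\subsection{Stable families}
A rank one integrable distribution on a deminormal variety $X$ is a derivation $\partial\colon\OO_X\to\OO_X(L)$ into a divisorial sheaf which is non-zero at each generic point. Here $L=K_\FF$. A family over $T$ consists of a flat proper morphism $f\colon X\to T$ with geometrically connected deminormal fibres of dimension $d$, a relative Mumford divisor $\Delta$, a flat family of divisorial sheaves $\OO_X(L)$, and an $\OO_T$-linear derivation $\partial\colon\OO_X\to\OO_X(L)$ which is a distribution on each fibre. As in \cite[\S2.7]{SSV}, it is {\bf stable} if:
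\begin{enumerate}[label=(S\arabic*)]
\item $(X,\Delta)\to T$ is locally stable, and $\Delta\to T$ is flat with reduced fibres;
\item $L$ is $\QQ$-Cartier;
\item every $\OO_X(jL+k(K_{X/T}+\Delta))$ is a flat family of divisorial sheaves;
\item the distribution on each fibre is slc, that is, its lift to the normalisation is lc;
\item $\partial(I_\Delta)\subset I_\Delta\cdot\OO_X(L)$ on the smooth locus of $f$;
\item $L+\epsilon(K_{X/T}+\Delta)$ is $f$-ample for all $0<\epsilon\ll1$.
\end{enumerate}
These families form $\MM^{d,1}$. Condition (S6) holds if and only if $L$ is $f$-nef and $K_{X/T}+\Delta+cL$ is $f$-ample for some $c>0$.

\begin{remark}
On a fibre, (S5) is the well-formedness of \cite[\S2.6]{SSV}, whose condition along the double locus is automatic. Over a reduced base it can be checked on fibres. Over a non-reduced base we impose it on the family itself. Since the condition is closed and not open, this is needed for representability.
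\end{remark}

If $T$ is smooth and $X$ is normal, then by \cite[4.55]{Kol23} the morphism $(X,\Delta)\to T$ is locally stable if and only if
\begin{equation}\label{eq:ls}
(X,\Delta+f^*\Sigma)\text{ is lc for every snc divisor $\Sigma$ on an open subset of }T.
\end{equation}

\subsection{The order of a derivation}
Let $\partial\neq0$ be a derivation of a function field $K$ of dimension $m$. For a valuation $w$ put
\[ w(\partial)=\inf_{g\in K^*}w(\partial g/g). \]
This is dual to the K\"ahler seminorm of \cite{Tem16}. Suppose that $w$ is quasi-monomial. Call $x_1,\dots,x_m\in K$ {\bf adapted} to $w$ if their initial forms are algebraically independent. For example, we may take equations of the divisors in which $w$ is monomial, together with units giving a transcendence basis on their intersection. The derivations $\delta_i=x_i\partial_{x_i}$ then satisfy $w(\delta_i)=0$, and
\begin{equation}\label{eq:order}
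w(\partial)=\min_i w(\partial x_i/x_i),\qquad A_X(w)=w(h),
\end{equation}
where in the second formula $h\,d\log x_1\wedge\dots\wedge d\log x_m$ generates $\omega_X$ at the centre of $w$. So $w(\partial)$ is unchanged by finite extensions of $K$. It is an integer on prime divisors, and it is rational piecewise linear on each cone of monomial valuations.

A {\bf model} of $\partial$ is a pair $(X,L)$, where $X$ is a normal variety with function field $K$ and $L$ is a $\QQ$-Cartier Weil divisor with $\partial\OO_X\subset\OO_X(L)$. If $L=\dv(g)$ on a local index one cover, then $g\partial$ is a vector field there, which we call a local generator. For any $\QQ$-Cartier $\QQ$-divisor $L$ set
\[ \rho_L(w)=w(\partial)+w(L). \]
In the notation of \cite{SSV}, \eqref{eq:order} gives $\rho_L(E)=-a(E,\FF)-\varepsilon(E)$. Hence a model is lc if and only if $\rho_L\le0$ on all quasi-monomial valuations centred on $X$.

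For a prime divisor $E\subset X$, we have $\rho_L(E)\ge0$ if and only if the local generators are regular and logarithmic along $E$. A regular vector field is logarithmic along $E$ as soon as it kills a function of non-zero order along $E$. In a family, this applies to every vertical divisor.

We use two further facts. Vector fields lift to normalisations \cite{Sei66}. A vector field on a normal variety is lc at a closed point if and only if it is non-singular there or has non-nilpotent linear part, and this condition is open \cite[I.ii.4, I.ii.6]{MP13}.

\subsection{Equivariant resolution}
Let $(X,L)$ be a model and let $D$ be a reduced divisor along which $\partial$ is logarithmic. The local index one covers of $L$ form a Deligne--Mumford stack over $X$. Apply functorial log resolution \cite{Kol07} to this stack and $D$. We get a smooth stack $\mathcal X$ whose coarse space $\pi\colon\tilde X\to X$ is projective and birational over $X$. We call this the {\bf orbifold resolution}.

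Let $\tilde D$ be the sum of $\pi^{-1}_*D$ and the exceptional divisors. Then $\tilde X$ has quotient singularities and $(\tilde X,\tilde D)$ is lc. The local generators lift to vector fields on $\mathcal X$ which are logarithmic along $\tilde D$ \cite[Corollary 4.7]{GKK10}. If $(X,L)$ is lc, then $\rho_L$ vanishes on the components of $\tilde D$. In that case $\pi^*L$ is integral and $(\tilde X,\pi^*L)$ is an lc model.

\begin{lemma}\label{lem:place}
Let $(X,L)$ be a model and let $(X,B)$ be sub-lc. If $\partial$ is logarithmic along $\Supp B$, then $\rho_L(w)\ge0$ for every lc place $w$ of $(X,B)$.
\end{lemma}
\begin{proof}
Take the orbifold resolution with $D=\Supp B$. On a chart, $w$ is monomial with respect to $\tilde D$. Now apply \eqref{eq:order}.
\end{proof}

\section{Deformations of log canonical singularities}\label{s:def}

The two results of this section extend \cite[Propositions 4.6 and 4.18]{SSV} to all dimensions. One implication of the first is close to \cite[Theorem 4.12]{SSV}. By convention, a vector field which vanishes on an irreducible component is not slc at any point of that component.

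\begin{proposition}\label{prop:fibre}
Let $(X,\Delta)\to T$ be locally stable with $T$ smooth, and let $\partial$ be an $\OO_T$-linear vector field on $X$. Then $\partial$ is slc at a closed point $x\in X_t$ if and only if $\partial|_{X_t}$ is slc at $x$.
\end{proposition}
\begin{proof}
If $\partial$ is non-singular at $x$, both conditions hold. Otherwise $\partial$ has a Jordan decomposition on $R=\widehat\OO_{X,x}$. Its semisimple part $\partial_s$ is a derivation whose eigenvectors span a dense subspace of $R$, and its formation commutes with equivariant local homomorphisms. The lift of $\partial$ to the normalisation is again singular. So $\partial$ is slc at $x$ if and only if $\partial_s\ne0$ on $R/\mathfrak q$ for each minimal prime $\mathfrak q$. Likewise $\partial|_{X_t}$ is slc at $x$ if and only if $\partial_s\neq0$ on $R/\mathfrak p$ for each prime $\mathfrak p$ minimal over $\mathfrak m_tR$.

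As $R$ is equidimensional, each $\mathfrak q$ lies in some $\mathfrak p$. Each $\mathfrak p$ contains some $\mathfrak q$. It thus suffices to show, for $\mathfrak q\subset\mathfrak p$, that $\partial_s=0$ on $R/\mathfrak p$ implies $\partial_s=0$ on $R/\mathfrak q$. The fibre is reduced, so the maximal ideal of $R_{\mathfrak p}$ is generated by $\mathfrak m_t$, which $\partial_s$ kills. Hence $\partial_s$ acts as zero on the graded ring of $R_{\mathfrak p}$. An eigenvector with non-zero eigenvalue is therefore zero in $R_{\mathfrak p}$, and so it lies in $\mathfrak q$.
\end{proof}

Passing to index one covers, the same holds for any family over a smooth base which satisfies (S1)--(S3).

\begin{proposition}\label{prop:crit}
Let $f\colon(X,\Delta)\to T$ be proper and locally stable with connected fibres, where $T$ is smooth, $X$ is normal and $\Delta$ is reduced. Let $(X,L)$ be an lc model of an $\OO_T$-linear derivation $\partial$ which is logarithmic along $\Delta$. Then these data form a family satisfying {\rm(S1)--(S5)}.
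\end{proposition}
\begin{proof}
The divisor $\Delta$ is flat with reduced fibres by \cite[2.79, 4.33]{Kol23}. Locally on $X$, let $X'\to X$ be the quasi-\'etale abelian cover defined by the classes of $L$ and $K_X+\Delta$. By \eqref{eq:ls} it is locally stable over $T$, so it is flat with deminormal fibres. The sheaves in (S3) are direct summands of $\OO_{X'}$, hence they are flat with $S_2$ fibres. Proposition \ref{prop:fibre}, applied to $X'$, shows that $\partial$ is slc on every fibre. In particular it vanishes on no component of a fibre.

It remains to show that $L$ is Cartier at each codimension one point $\xi$ of a fibre $X_t$. If $X_t$ is smooth at $\xi$ then so is $X$, so assume that $\xi$ is a node. Let $X''$ be the index one cover of $L$ at $\xi$, which is again locally stable over $T$. Its group $\mu$ fixes the preimage $W$ of $\bar\xi$ pointwise, and acts on a local generator by a faithful character. Since $X''_t/\mu=X_t$ has two analytic branches along $\bar\xi$, so does $X''_t$ along $W$, and $\mu$ preserves each of them. On such a branch the generator is tangent to $W$ and lc. So it has non-zero image in the logarithmic tangent space at the generic point of $W$. The group $\mu$ acts trivially on that space, and therefore $\mu$ is trivial.
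\end{proof}

\section{Log canonical models of vector fields}\label{s:lc}

In this section we prove the following.

\begin{theorem}\label{thm:lc}
Let $(X,L)$ be a model of $\partial$ with $X$ $\QQ$-factorial and klt. Then there are a $\QQ$-factorial klt variety $Y$, projective and birational over $X$, and an lc model $(Y,L_Y)$ which coincides with $(X,L)$ over the locus where the latter is lc.
\end{theorem}

Put $m=\dim X$ and
\[ s(X,L)=\inf\{A_X(w)/\rho_L(w)\ :\ w\text{ quasi-monomial, centred on }X,\ \rho_L(w)>0\}. \]
The model is lc exactly when $s(X,L)=\infty$. Both $A_X$ and $\rho_L$ are preserved by quasi-\'etale covers. So $s$ can be computed on finitely many {\bf charts}, by which we mean affine Galois quasi-\'etale covers of open subsets on which $K_X$ and $L$ are trivial. On a chart we write $\partial$ for a local generator.

We also need to treat a point $\zeta$ of a chart as a closed point. Choose a purely transcendental subfield $k_0\subset\OO_\zeta$ over which the residue field is finite, and let $k\cong\CC$ be its algebraic closure. A localisation of $\OO_\zeta\otimes_{k_0}k$ at a maximal ideal is the local ring of a closed point on a klt $k$-variety, the {\bf transverse germ} at $\zeta$. It is ind-\'etale over $\OO_\zeta$. So $\partial$ extends to it, possibly not $k$-linearly, and log discrepancies and orders of $\partial$ are unchanged.

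\subsection{Divisors computing the threshold}
On a chart $\Spec R$, let $\fa_j\subset R$ be the ideal generated by the products $\partial^{j_1}g_1\cdots\partial^{j_k}g_k$ with $g_i\in R$ and $\sum j_i\ge j$. This is a graded sequence with $\partial\fa_j\subset\fa_{j+1}$. Every valuation centred on the chart satisfies $w(\partial)\le w(\fa_\bullet)$.

\begin{lemma}\label{lem:flow}
If $\lct(\fa_\bullet)$ is finite and is computed by a quasi-monomial valuation $w$, then $w(\partial)=w(\fa_\bullet)$.
\end{lemma}
\begin{proof}
Normalise $w(\fa_\bullet)=1$ and suppose that $a=w(\partial)<1$. Embed $(K,w)$ in a complete algebraically closed valued field, and choose $a'\in(a,1)$ in its value group. Let $\mathcal T$ be the Tate algebra of series $F=\sum F_ju^j$ with $w(F_j)-ja'\to\infty$. It carries the Gauss valuation $\nu(F)=\min_j(w(F_j)-ja')$. Since $\partial^jg\in\fa_j$, the formal flow
\[ \Phi(g)=\sum_{j\ge0}\frac{\partial^jg}{j!}u^j \]
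is an injective ring homomorphism $R\to\mathcal T$. Then $w'=\nu\circ\Phi$ is a valuation, and $w'(g)\ge l$ for $g\in\fa_l$ and $l\ge0$. So $w'$ is centred on the chart and $w'(\fa_\bullet)\ge1$. We will show that
\begin{equation}\label{eq:drop}
A(w')\le A(w)-(a'-a),
\end{equation}
which contradicts the choice of $w$.

Let $\Omega$ generate the canonical sheaf. Take $g_1,\dots,g_m\in R$ with $dg_1\wedge\dots\wedge dg_m=J\Omega\neq0$, so that $J\in R$. Put $G_i=\Phi(g_i)$, and write $dG_1\wedge\dots\wedge dG_m=G\Omega$, where $d$ is applied to the coefficients. Choose $x_1,\dots,x_m$ adapted to $w$, and write $\Omega=h\,d\log x_1\wedge\dots\wedge d\log x_m$ and $\partial=\sum c_j\delta_j$. By \eqref{eq:order}, $w(h)=A(w)$ and we may assume $w(c_1)=a$. Since $\partial G_i=dG_i/du$,
\[ c_1hG=\det\big(dG_i/du,\ \delta_2G_i,\ \dots,\ \delta_mG_i\big)_{1\le i\le m}. \]
The $\delta_j$ do not decrease $\nu$, and $d/du$ increases it by at least $a'$. Hence $G\in\mathcal T$ and
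\[ \nu(G)\ge\sum w'(g_i)+(a'-a)-A(w). \]

Next we show that $\nu(G)=w'(J)$. The Lie derivative satisfies $\mathcal L_\partial\Omega=g\Omega$ with $g\in R$. Write $\exp(u\mathcal L_\partial)\Omega=\Theta\Omega$. Then $G=\Phi(J)\Theta$ and $d\Theta/du=\Phi(g)\Theta$. So $\Theta$ is a meromorphic function on the disc whose logarithmic derivative is analytic. It therefore has no zeros or poles, and its absolute value is constant. As $\Theta(0)=1$, we get $\nu(G)=\nu(\Phi(J))=w'(J)$.

We have proved that
\[ w'\big((d\log g_1\wedge\dots\wedge d\log g_m)/\Omega\big)\ge(a'-a)-A(w) \]
for non-zero $g_i\in R$. By additivity of $d\log$ it holds for all $g_i\in K^*$. Apply it to local coordinates at the centre of $w'$ on a log resolution $(Y,\sum D_i)$, including equations of the $D_i$ through that centre. This gives $\sum A(D_i)w'(D_i)\le A(w)-(a'-a)$. The supremum of the left hand side over all log resolutions is $A(w')$ by definition, so \eqref{eq:drop} follows.
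\end{proof}

Suppose that $s=s(X,L)<\infty$. A {\bf minimiser} is a quasi-monomial valuation with $A_X(w)=s\rho_L(w)>0$. Let $Z(X,L)$ be the closure of the set of centres of minimisers.

\begin{proposition}\label{prop:min}
The set $Z(X,L)$ is non-empty, and each of its generic points $\zeta$ is the centre of a prime divisor $E$ over $X$ which is a minimiser. Moreover:
\begin{enumerate}
\item there is a projective birational morphism $\pi\colon Y\to X$ with $Y$ $\QQ$-factorial, such that $E=\pi^{-1}(\bar\zeta)$, $-E$ is $\pi$-ample, and $\pi$ is an isomorphism outside $E$;
\item $A_X(w)\ge A_X(E)\,w(E)$ for every valuation $w$ centred on $X$, and a quasi-monomial valuation centred at $\zeta$ for which equality holds is a minimiser.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite[Theorem 1.1]{Xu20}, a finite log canonical threshold of a graded sequence on a klt variety is computed by a quasi-monomial valuation. With Lemma \ref{lem:flow}, this shows that the value of $s$ on a chart is $\lct(\fa_\bullet)$ and is attained when finite. In particular minimisers exist.

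On a chart, the centres of minimisers lie in the set
\[ Z'=\{x:\lct_x(\fa_\bullet)\le s\}=\bigcap_j\{x:j\lct_x(\fa_j)\le s\}, \]
which is closed. A generic point of $Z'$ becomes an isolated point of this set in the transverse germ. Xu's theorem there, with Lemma \ref{lem:flow}, gives a minimiser centred at that point. So $Z'$ is the preimage of $Z(X,L)$, and $\zeta$ is the centre of a minimiser $w$.

The valuation $w$ lies in the relative interior of a rational cone of monomial valuations on which $A_X$ and $\rho_L$ are linear. The function $A_X-s\rho_L$ is non-negative, so it vanishes on this cone. A rational interior point gives $E$.

Let $\mathfrak b_j\subset\OO_X$ be the ideal of functions of order at least $j$ along $E$. On a chart of degree $q$ the ideals $\fa_j$ are Galois invariant, and the norm of an element of $\fa_j$ has order at least $qj\rho_L(E)$ along $E$. Taking general elements, we get $w(\fa_\bullet)\ge\rho_L(E)w(\mathfrak b_\bullet)$ for all $w$. Hence
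\begin{equation}\label{eq:chain}
A_X(w)\ \ge\ s\,w(\fa_\bullet)\ \ge\ A_X(E)\,w(\mathfrak b_\bullet).
\end{equation}

If $E$ is a divisor on $X$, take $Y=X$. Otherwise, \eqref{eq:chain} gives $j\lct(\mathfrak b_j)>A_X(E)-1$ for some $j$. So locally on $X$ there is a klt pair $(X,B)$ with $A_{X,B}(E)<1$, and $E$ can be extracted by \cite[Corollary 1.4.3]{BCHM}. As $X$ is $\QQ$-factorial, the exceptional locus is $E$ and $-E$ is relatively ample. The local extractions therefore glue to $Y=\Proj\bigoplus\mathfrak b_j$. In both cases $w(E)=w(\mathfrak b_\bullet)$, so (2) follows from \eqref{eq:chain} and Lemma \ref{lem:flow}.
\end{proof}

\subsection{Non-vanishing on cones}

\begin{lemma}\label{lem:nv}
Given $m$ and $\epsilon>0$, there is $b\in\ZZ_{>0}$ with the following property. If $W$ is a projective $\QQ$-factorial $\epsilon$-lc variety of Fano type of dimension at most $m$, and $M$ is a nef Weil divisor on $W$, then $|bM|\ne\emptyset$.
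\end{lemma}
\begin{proof}
We use induction on $\dim W$. If $M$ is big, then $M-K_W$ is big, and a bounded multiple of $M$ defines a birational map by \cite[Theorem 1.1]{Bir23a}. Otherwise $M$ is semi-ample and defines a contraction $W\to Z$ with $\dim Z<\dim W$. Running a $K_W$-MMP over $Z$, we may assume that there is a Mori fibre space $g\colon W\to V$ over $Z$.

A general fibre $F$ is an $\epsilon$-lc Fano variety, and $M|_F$ is torsion, say of order $q$. The associated quasi-\'etale cover is an $\epsilon$-lc Fano variety of volume $q\vol(-K_F)$. Such varieties are bounded \cite{Bir21a}, so $q$ is bounded. Now $qM$ is linearly equivalent to a vertical divisor, which equals $g^*M_V$ for a nef $\QQ$-divisor $M_V$.

By \cite[Theorem 1.1]{Bir23b} there is $\delta=\delta(m,\epsilon)>0$ such that $V$ is $\delta$-lc and the fibres of $g$ over codimension one points have multiplicities at most $1/\delta$. So a bounded multiple of $M_V$ is integral. Since $V$ is $\QQ$-factorial and of Fano type, induction applies.
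\end{proof}

\begin{proposition}\label{prop:cone}
There are $n,b\in\ZZ_{>0}$, depending only on $m$, with the following property. Let $R=\bigoplus_{j\ge0}R_j$ be a finitely generated graded domain with $R_0=k\cong\CC$ and $1\le\dim R\le m$. Suppose that $C=\Spec R$ is klt and that $\omega_C$ is generated by a form $\Omega$ of degree $\kappa$. If $R$ has a non-zero derivation $\partial$ of degree $e>0$, not necessarily $k$-linear, then $R_{b(n\kappa+e)}\neq0$.
\end{proposition}
\begin{proof}
{\bf Step 1.} {\it We choose a complement and reduce to the case where $\partial$ preserves it.}

We may assume that the degrees occurring in $R$ are coprime. By Demazure's construction, $R=\bigoplus H^0(S,\lfloor jH\rfloor)t^j$ for an ample $\QQ$-divisor $H=\sum H_PP$ on $S=\Proj R$. Let $m_P$ be the denominator of $H_P$ and put $B=\sum(1-1/m_P)P$. Write $\Omega=t^\kappa\omega\wedge dt/t$ and $K_S=\dv\omega$. Then $(S,B)$ is klt, $\kappa>0$ and $K_S+B=-\kappa H$.

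By \cite[Theorem 1.7]{Bir19} there are $n=n(m)$ and $B^+\ge B$ such that $(S,B^+)$ is lc and $n(K_S+B^+)=\dv h$ for a rational function $h$. Thus $\sigma=ht^{n\kappa}$ is a non-zero element of $R_{n\kappa}$. If $\partial\sigma\ne0$, then $R_{n\kappa+e}\neq0$. If $\partial k\ne0$, then $R_e\ne0$ and the same conclusion holds. So assume that $\partial$ is $k$-linear and $\partial\sigma=0$. It suffices to show that $R_{be}\ne0$ for a bounded $b$.

The pluricanonical form $\theta=\Omega^n/\sigma=(\omega\wedge dt/t)^n/h$ defines the lc pair $(S,B^+)\times(\PP^1,0+\infty)$. So it defines a sub-lc pair on every normal variety with function field $k(S)(t)$. Any Gauss extension $\tilde u$ of an lc place $u$ of $(S,B^+)$ is an lc place of $\theta$. Put
\[ r(u)=\tilde u(t^{-e}\partial). \]
By \eqref{eq:order} this is independent of $\tilde u(t)$, piecewise linear in $u$, and integral on prime divisors.

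\medskip
{\bf Step 2.} {\it We attach a divisor to each crepant model of $(S,B^+)$.}

Call a $\QQ$-factorial projective variety $W$ birational to $S$ \emph{admissible} if each prime divisor $P\subset W$ is a divisor on $S$ or an lc place of $(S,B^+)$. Let $G_W$ be the $\QQ$-divisor whose coefficient at $P$ is $-r(P)$ if $P$ is an lc place, and $eH_P$ otherwise. In the second case $1/m_P\ge A_{S,B^+}(P)\ge1/n$. So $n!\,G_W$ is integral. We claim that
\begin{enumerate}[label=(\alph*)]
\item $r(u)+u(G_W)\ge0$ for every lc place $u$ of $(S,B^+)$;
\item there is no contraction $g\colon W\to Z$ with $\dim Z<\dim W$ and $-G_W$ ample over $Z$.
\end{enumerate}
Let $g\colon W\to Z$ be either the identity or a contraction as in (b). Consider the normal variety
\[ \tilde Z=\Spec_Z\bigoplus_{j\in\ZZ}g_*\OO_W(\lfloor jG_W/e\rfloor)\,t^j. \]
In the first case it is a Seifert $\mathbb G_m$-bundle over $W$. In the second it is the union of that bundle and a vertex of codimension at least two. Each prime divisor on $\tilde Z$ is either a divisor on $C$, or lies over an lc place $P$, and then $\partial$ has order zero along it by the definition of $G_W$. Since $\partial\sigma=0$, it follows that $\partial$ is a vector field on $\tilde Z$, logarithmic along $\Supp\dv\theta$. By Lemma \ref{lem:place}, $\partial$ has non-negative order at each lc place of $\theta$ centred on $\tilde Z$.

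For $g$ the identity, the extension with $\tilde u(t)=u(G_W)/e$ gives (a). For $g$ as in (b), only terms with $j\le0$ occur. So the divisor $t=\infty$ is an lc place centred on $\tilde Z$. But $\partial$ has order $-e<0$ along it. This proves (b).

\medskip
{\bf Step 3.} {\it We make $G_W$ nef on a model with bounded singularities.}

Take a log resolution of $(S,\Supp B^+\cup\Supp H)$, and refine it toroidally until $r$ is linear on each cone of lc places. An MMP over $S$ yields a $\QQ$-factorial dlt modification $W_0$ of $(S,B^+)$ which is isomorphic to this resolution near the generic points of the lc strata. The function $r(u)+u(G_{W_0})$ is linear on each cone of lc places and vanishes on its rays. So it vanishes identically.

Extracting lc places of $(S,B^+)$ preserves the property of being of Fano type. So we may run a $G_{W_0}$-MMP, and all its steps are admissible. By (b) it ends with a model $W_1$ on which $G_{W_1}$ is nef. We have $u(G_{W_1})\le u(G_{W_0})$ for every $u$, so (a) gives $r(u)+u(G_{W_1})=0$ on all lc places.

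Let $W_2\to W_1$ be a $\QQ$-factorial dlt modification of the crepant transform of $(S,B^+)$. Then $W_2$ is admissible and of Fano type. By the last equality, $G_{W_2}$ is the pull-back of $G_{W_1}$, so it is nef. A prime divisor with $A_{W_2}<1/n$ would be an lc place of the dlt pair, hence centred in the smooth locus of $W_2$, which is impossible. So $W_2$ is $\frac1n$-lc.

Lemma \ref{lem:nv} now gives a bounded $b$ and a rational function $h'$ with $\dv h'+bG_{W_2}\ge0$. Then also $\dv h'+bG_{W_0}\ge0$. The push-forward of $G_{W_0}$ to $S$ is at most $eH$, because $\partial$ is logarithmic along $\dv\sigma$. Therefore $h't^{be}\in R_{be}$.
\end{proof}

\subsection{The ascending chain condition}
We recall two facts about Koll\'ar components, that is, exceptional divisors of plt blow-ups of a closed klt point; see \cite[\S2]{LX20}. First, the log canonical threshold of an ideal primary to the maximal ideal is computed by a Koll\'ar component. Second, the graded ring of a Koll\'ar component $v$ is the coordinate ring of an orbifold cone over a log Fano pair, so its spectrum is klt. If $\Omega$ generates the canonical sheaf at the point, then its initial form has degree $A(v)$ and generates the canonical sheaf of the cone.

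\begin{proposition}\label{prop:acc}
The finite values of $s(X,L)$, for $X$ $\QQ$-factorial and klt of dimension $m$, satisfy the ACC.
\end{proposition}
\begin{proof}
Let $n,b$ be as in Proposition \ref{prop:cone}. We show that $1/(b(n+1/s))$ is the log canonical threshold of an ideal on a klt variety of dimension at most $m$. This is a strictly increasing function of $s$, and such thresholds satisfy the ACC by \cite[Theorem 1.1]{HMX14}.

\medskip
{\bf Step 1.} {\it We degenerate to a cone.}

Take $\zeta$ and $E$ as in Proposition \ref{prop:min}, and pass to the transverse germ of a chart at a point over $\zeta$. Let $v$ be a Koll\'ar component computing the threshold of the pull-back of $\pi_*\OO_Y(-jE)$, for $j$ sufficiently divisible. By Proposition \ref{prop:min}(2), $v$ is a minimiser. So $s=\kappa/e$, where $\kappa=A(v)$ and $e=v(\partial)$. Let $R$ be the graded ring of $v$ and $C=\Spec R$. The initial part $\partial'$ of $\partial$ is a non-zero derivation of $R$ of degree $e$.

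We claim that every $\mathbb G_m$-invariant divisorial valuation $w$ centred on $C$ satisfies
\begin{equation}\label{eq:cone}
A_C(w)\ge s\,w(\partial').
\end{equation}
This is clear if $w$ is a multiple of the degree. Otherwise $w$ restricts to a multiple of a divisor $F$ over the Koll\'ar component $S$. Choose a smooth model on which $F$ is the transverse intersection of $S=\{x_1=0\}$ with $\{x_2=0\}$. Let $w_q$ be the monomial valuation with weights $q+w(\ini_vx_1)$ and $w(\ini_vx_2)$. For each fixed function $g$ we have
\[ w_q(g)=q\,v(g)+w(\ini_vg)\qquad\text{for }q\gg0. \]
Complete $x_1,x_2$ by units to a transcendence basis over $\CC$ adapted to all $w_q$. This basis is also adapted to $v$, and its initial forms are adapted to $w$. So \eqref{eq:order} gives $A(w_q)=q\kappa+A_C(w)$ and $w_q(\partial)=qe+w(\partial')$ for $q\gg0$. Since $A(w_q)\ge s\,w_q(\partial)$ and $\kappa=se$, we obtain \eqref{eq:cone}.

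\medskip
{\bf Step 2.} {\it We compute a threshold on the cone.}

Put $l=b(n\kappa+e)$, and let $\mathfrak c$ be the ideal generated by $R_l$. It is non-zero by Proposition \ref{prop:cone}. We claim that $\lct(\mathfrak c)=\kappa/l=1/(b(n+1/s))$. The degree valuation gives $\lct(\mathfrak c)\le\kappa/l$.

Suppose that the inequality is strict. Then $\lct(\mathfrak c+\mathfrak m^j)<\kappa/l$ for $j\gg0$, where $\mathfrak m$ is the ideal of the vertex. Let $w$ be a Koll\'ar component computing this threshold. It is $\mathbb G_m$-invariant, being an lc place of an invariant ideal, and
\[ w(\mathfrak c)>lA_C(w)/\kappa=b(n+1/s)A_C(w). \]
The ring $\gr_wR$ is bigraded. It has a canonical generator of bidegree $(\kappa,A_C(w))$ and a non-zero derivation of bidegree $(e,w(\partial'))$. Put $l'=b(nA_C(w)+w(\partial'))$. Give bidegree $(\alpha,\beta)$ the degree $q\alpha+\beta$, with $q\gg0$. By Proposition \ref{prop:cone}, some bidegree with $q\alpha+\beta=ql+l'$ occurs.

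All bidegrees that occur satisfy $0\le\beta\le c\alpha$ for a constant $c$. For large $q$ this forces $(\alpha,\beta)=(l,l')$. Hence $w(\mathfrak c)\le l'$, and $l'\le b(n+1/s)A_C(w)$ by \eqref{eq:cone}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lc}]
Suppose that $s=s(X,L)<\infty$. Take $\pi\colon Y\to X$ and $E$ as in Proposition \ref{prop:min}, and put $L_Y=\pi^*L-\rho_L(E)E$. Then $\rho_{L_Y}(E)=0$, so $(Y,L_Y)$ is a model. It differs from $(X,L)$ only over the non-lc locus. We have
\[ A_Y(w)=A_X(w)-(A_X(E)-1)\,w(E), \]
so $Y$ is klt by Proposition \ref{prop:min}(2). Since $A_X(E)=s\rho_L(E)$,
\[ A_Y(w)-s\rho_{L_Y}(w)=A_X(w)-s\rho_L(w)+w(E). \]
Thus $s(Y,L_Y)\ge s$. If equality holds, the minimisers of $(Y,L_Y)$ are those of $(X,L)$ whose centre is not in $\bar\zeta$. In that case $Z(Y,L_Y)$ has fewer irreducible components than $Z(X,L)$. So finitely many repetitions strictly increase $s$. By Proposition \ref{prop:acc} we reach $s=\infty$ after finitely many steps.
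\end{proof}

\section{Minimal models and openness of stability}\label{s:open}

We use the following theorem of McQuillan \cite{McQ05}; see also \cite[\S1]{CS25}.

\begin{theorem}\label{thm:mcq}
Let $\FF$ be an lc rank one foliation on a smooth Deligne--Mumford stack with trivial generic stabiliser and projective coarse space. There is a finite sequence of contractions and flips of $K_\FF$-negative extremal rays, each spanned by a curve tangent to the foliation, through foliated stacks of the same kind. It ends either with $K_\FF$ nef or with a contraction of fibre type of such a ray.
\end{theorem}

\begin{proposition}\label{prop:nef}
Let $T$ be a projective variety with generic point $\eta$. Let $X^\circ\to T^\circ$ be projective and surjective over a dense open subset. Let $(X^\circ,L^\circ)$ be an lc model of a $\CC(T)$-linear derivation $\partial$, with $L^\circ_\eta$ nef. Then there is a projective lc model $(V,L_V)$, with a morphism $V\to T$, such that:
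\begin{enumerate}
\item $L_V$ is nef;
\item there is a birational morphism $V_\eta\to X^\circ_\eta$ which pulls $L^\circ$ back to $L_V$, and $\partial$ is logarithmic along its exceptional divisors.
\end{enumerate}
\end{proposition}
\begin{proof}
After an orbifold resolution we may assume that $X^\circ$ is $\QQ$-factorial and klt. It then has a projective $\QQ$-factorial klt compactification $X\to T$. Indeed, take a log resolution of any normal compactification, with exceptional divisor $F$, and run a relative $(K+(1-\epsilon)F)$-MMP. Extend $L^\circ$ to $X$ with large coefficients along the boundary, so that $(X,L)$ is a model. By Theorem \ref{thm:lc} and another orbifold resolution, we may assume that $(X,L)$ is lc and that $X$ is the coarse space of a smooth stack $\mathcal X$ on which $L$ is Cartier.

The local generators on $\mathcal X$ may vanish along a divisor $\Gamma$. To apply Theorem \ref{thm:mcq} we remove these zeros by passing to a $\PP^1$-bundle. Write a local generator as $x\partial'$, where $\Gamma=\{x=0\}$. Its linear part is non-nilpotent along $\Gamma$, so $\partial'x$ is a unit there. The bundle $\mathcal P=\PP(\OO\oplus\OO(\Gamma))$ has function field $\CC(X)(z)$, where $y=xz$ is a local fibre coordinate. Extend $\partial$ by $\partial z=0$, so that $x\partial'(y)=(\partial'x)y$. The local generators are then vector fields on $\mathcal P$, with zeros in codimension at least two and non-nilpotent linear parts. They define an lc foliation whose canonical divisor is the pull-back of $L$.

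Apply Theorem \ref{thm:mcq} to $\mathcal P$. Curves tangent to the foliation are vertical, so each step takes place over $T$. Since $L$ is nef on the generic fibre, that fibre is untouched. We therefore reach $\mathcal P'$ on which the transform $L'$ of $L$ is nef. Let $V$ be the normalisation of the closure of $\{z=1\}$ in the coarse space of $\mathcal P'$, and let $L_V=L'|_V$. Then $V_\eta=X_\eta$, so (1) and (2) hold.

On a common resolution, the pull-back of $L$ minus that of $L'$ is effective and vertical, by the negativity lemma. Restricting to $z=1$ gives $\rho_{L_V}\le\rho_L\le0$. On the other hand, the local generators on $\mathcal P'$ are tangent to the closure of $\{z=1\}$ and lift to its normalisation. There they are logarithmic along every vertical divisor. So $\rho_{L_V}=0$ on the vertical divisors of $V$. Hence $L_V$ is integral and $(V,L_V)$ is an lc model.
\end{proof}

\begin{theorem}\label{thm:open}
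Let $(X,\Delta,L,\partial)\to T$ be a projective family satisfying {\rm(S1)--(S3)} and {\rm(S5)}, with $T$ of finite type. The set of points of $T$ with stable fibre is open.
\end{theorem}
\begin{proof}
Openness can be checked after a proper surjective base change, so we may assume that $T$ is smooth. By Proposition \ref{prop:fibre}, the locus where (S4) fails is the image of the non-slc locus of the total space. This image is closed, so we may assume (S4).

For each $c$, ampleness of $K_{X_t}+\Delta_t+cL_t$ is an open condition. It remains to show that $U=\{t:L_t\text{ is nef}\}$ is open. This set is stable under generisation, by openness of ampleness. Let $\eta\in U$. Restrict the family to a smooth open subset of $\overline{\{\eta\}}$. By Proposition \ref{prop:fibre}, the components of the normalised total space are lc models, so Proposition \ref{prop:nef} applies to each of them. Over a dense open subset of $\overline{\{\eta\}}$, the resulting varieties $V$ cover $X$, and $L$ pulls back to the nef divisors $L_V$. So $U$ contains this subset. These two properties imply that $U$ is open.
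\end{proof}

\section{Separatedness}

The next result is \cite[Theorem 5.1]{SSV}. The proof given there uses a lemma stated for surfaces, so we include the argument.

\begin{proposition}\label{prop:sep}
Let $f_i\colon(X_i,\Delta_i,L_i,\partial_i)\to C$, $i=1,2$, be stable families over a smooth curve. An isomorphism between them over $C\setminus\{0\}$ extends uniquely over $C$.
\end{proposition}
\begin{proof}
Choose $c>0$ such that both divisors $H_i=K_{X_i/C}+\Delta_i+cL_i$ are relatively ample. Let $Q$ be a component of $X_{1,0}$. Regard it as a valuation on the corresponding components of the normalisations of $X_1$ and $X_2$, with the conductors added to the boundaries. These components are models of one derivation. They are lc by Proposition \ref{prop:fibre}, and the underlying pairs are locally stable over $C$. Hence
\[ \rho_{L_1}(Q)=0\ge\rho_{L_2}(Q),\qquad A_{X_1,\Delta_1+X_{1,0}}(Q)=0\le A_{X_2,\Delta_2+X_{2,0}}(Q). \]
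So for sufficiently divisible $k$, a local section of $f_{2*}\OO(kH_2)$ is regular at $Q$ as a rational section of $\OO(kH_1)$. Since $X_1$ is $S_2$, we get $f_{2*}\OO(kH_2)\subset f_{1*}\OO(kH_1)$. By symmetry equality holds, and taking $\Proj$ gives $X_1\cong X_2$. This isomorphism matches the boundaries by flatness. It matches $(L_i,\partial_i)$ in codimension one, because $\rho_{L_i}(Q)=0$, and hence everywhere.
\end{proof}

\section{Properness}

\begin{theorem}\label{thm:red}
Let $T$ be a projective variety. Let $(X^\circ,\Delta^\circ,L^\circ,\partial)$ be a stable family over a dense open subset of $T$, with normal generic fibre. Then there are an alteration $T'\to T$, with $T'$ smooth and projective, and a stable family $(X,\Delta,L,\partial)\to T'$ which agrees with the pull-back of the given family over a dense open subset. Moreover, $L$ is nef on $X$.
\end{theorem}
\begin{proof}
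{\bf Step 1.} {\it We construct a locally stable model dominating a nef model of $\partial$.}

By Propositions \ref{prop:fibre} and \ref{prop:nef} we have an lc model $(V,L_V)\to T$ with $L_V$ nef. Its properties persist when we replace $T$ by an alteration and $V$ by the normalised main component of the base change. Indeed, $\rho$ is unchanged by finite extensions, and the local generators lift and are logarithmic along vertical divisors.

Apply weak semistable reduction \cite{AK00,ADK13} and take a small $\QQ$-factorialisation. We may then assume that $T$ is smooth and that there is a projective birational morphism $Y\to V$, with $Y$ $\QQ$-factorial and klt, such that $(Y,D)\to T$ is locally stable. Here $D$ is the horizontal divisor whose generic fibre is the sum of the strict transform of $\Delta^\circ_\eta$ and the exceptional divisors of $Y_\eta\to X^\circ_\eta$.

\medskip
{\bf Step 2.} {\it We pass to the ample model.}

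Let $P$ be the pull-back of $L_V$ to $Y$, and choose $r>0$ with $rP$ Cartier. Choose $c>2r\dim Y$ such that $K_{X^\circ}+\Delta^\circ+cL^\circ$ is ample on the generic fibre. For rational $c'\ge c$, consider the generalised lc pair $(Y,D+c'P)$ with nef part $c'P$. Its lc centres dominate $T$, by \eqref{eq:ls}. Over a dense open subset of $T$, the divisor $K_Y+D+c'P$ is the sum of the pull-back of an ample divisor on $X^\circ$ and an effective exceptional divisor. So it has a good minimal model over that subset. By \cite[Theorem 1.3]{LX23}, these two facts imply that it has a good minimal model over $T$.

Run a $(K_Y+D+cP)$-MMP over $T$ with scaling of an ample divisor. It terminates \cite[Theorem 4.1]{HL22} with a model $(Y',D'+cP')$. By the bound on lengths of extremal rays and the choice of $c$, each step is $P$-trivial and $rP$ stays Cartier, as in \cite[Lemma 4.4]{BZ16}. So $Y'$ is a minimal model for every $c'\ge c$, and each $K_{Y'}+D'+c'P'$ is semi-ample over $T$.

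For $c'>c$ these divisors vanish on the same curves, so they define the same birational contraction $Y'\to X$ over $T$. Hence $K_{Y'}+D'$ and $P'$ are pull-backs of $\QQ$-Cartier $\QQ$-divisors $K_X+\Delta$ and $L$. Property \eqref{eq:ls} is preserved throughout, so $f\colon(X,\Delta)\to T$ is locally stable. Its generic fibre is the given one. The divisors $L$ and $L_V$ have the same pull-back to a common resolution. Thus $L$ is nef, (S6) holds, and $\rho_L=\rho_{L_V}\le0$.

\medskip
{\bf Step 3.} {\it We show that $\rho_L(Q)=0$ for every vertical prime divisor $Q\subset X$.}

Since $f$ is flat with reduced fibres, $Q$ is a reduced component of $f^*\Sigma$ for a prime divisor $\Sigma\subset T$. Shrink $T$ around the generic point of $\Sigma$. On $V$, the derivation $\partial$ is logarithmic along the strict transform of $\Delta$, the exceptional divisors of $V_\eta\to X_\eta$, and the preimage of $\Sigma$. Let $(\tilde V,\tilde D)$ be the orbifold resolution of their union.

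On a common resolution with projections $p$ to $\tilde V$ and $q$ to $X$, put
\[ F=p^*(K_{\tilde V}+\tilde D)-q^*(K_X+\Delta+f^*\Sigma). \]
We have $p_*F\ge0$, because $(X,\Delta+f^*\Sigma)$ is lc and $\tilde D$ contains every divisor of $\tilde V$ which is exceptional over $X$. The divisor $-F$ is $p$-nef, because $K_X+\Delta+cL$ is $f$-nef and $q^*L$ is pulled back from $\tilde V$. The negativity lemma gives $F\ge0$. As $Q$ is an lc place of $(X,\Delta+f^*\Sigma)$, it is therefore an lc place of $(\tilde V,\tilde D)$. Lemma \ref{lem:place} gives $\rho_L(Q)\ge0$, as required.

\medskip
It follows that $L$ is integral and that $(X,L)$ is an lc model. The derivation is logarithmic along $\Delta$, since $\Delta$ is horizontal. Proposition \ref{prop:crit} shows that the family is stable.
\end{proof}

\section{The moduli stack}\label{s:stack}

\begin{theorem}\label{thm:stack}
For every $d\ge1$, $\MM^{d,1}$ is a separated Deligne--Mumford stack locally of finite type over $\CC$. The reduced closure of any point with normal underlying variety is proper. In particular, the valuative criterion of properness holds for families with normal generic fibre over any DVR containing $\CC$.
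\end{theorem}
\begin{proof}
Fix positive integers $N,c$ and three polynomials. Consider the stable families for which:
\begin{itemize}
\item $NL$ and $N(K_{X/T}+\Delta)$ are Cartier;
\item $H=N(K_{X/T}+\Delta+cL)$ is very ample and has no higher cohomology on the fibres;
\item $\OO_X$, $\OO_\Delta$ and $\OO_X(L)$ have the given Hilbert polynomials.
\end{itemize}
By (S3) these families form an open substack, and such substacks cover $\MM^{d,1}$.

We parametrise the families embedded by $H$ as in \cite[\S10]{SSV}, using Hilbert schemes for $X$ and $\Delta$ and the space of quotient husks of $\Omega^1_{X/T}$ for $\partial$. Conditions (S1)--(S3) with the given indices are representable by \cite[3.2, 3.31, 6.24]{Kol23}, exactly as in the first paragraph of the proof of \cite[Theorem 6.6]{SSV}. The condition that $\OO(1)\cong\OO(H)$ locally on the base is representable by \cite[3.22]{Kol23}. None of this uses $d=2$.

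Condition (S5) is closed. To see this, work locally on the base. Choose a hypersurface which contains the points of $\Delta$ where $f$ is not smooth, but no component of a fibre of $\Delta$. Its complement in $\Delta$ is affine and fibrewise dense. Its coordinate ring is a union of vector bundles under split inclusions, so it is projective over the base. Now (S5) is the vanishing of a section of a line bundle on this complement.

Finally, (S4) and (S6) define an open subspace, by Theorem \ref{thm:open}. Each of our open substacks is therefore the quotient of a separated algebraic space of finite type by a projective linear group. The diagonal of $\MM^{d,1}$ is affine, and it is proper by Proposition \ref{prop:sep}. So it is finite, and in characteristic zero the stack is Deligne--Mumford.

Let $\mathcal Z$ be the reduced closure of a point with normal underlying variety. Choose a variety mapping dominantly to $\mathcal Z$. Theorem \ref{thm:red} gives a morphism $T'\to\mathcal Z$ from a projective variety, with dense image. As $\mathcal Z$ is separated, this morphism is proper, hence surjective. So $\mathcal Z$ is of finite type and proper.
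\end{proof}

\begin{theorem}\label{thm:proj}
Let $\mathcal Z\subset\MM^{d,1}$ be the reduced closure of finitely many points with normal underlying variety. Then $\mathcal Z$ is proper and its coarse moduli space is projective.
\end{theorem}
\begin{proof}
Properness was just shown. Choose integers $c>0$ and $N\ge2$ such that, on the universal family over $\mathcal Z$, the divisor $H=N(K+\Delta+cL)$ is relatively very ample and $\OO(2H+L)$ is relatively globally generated. We use the following vanishing theorem \cite[Theorem 1.7]{Fuj14}: on a projective slc pair $(X,\Delta)$, a $\QQ$-Cartier Mumford divisor $D$ with $D-(K_X+\Delta)$ ample has no higher cohomology.

\medskip
{\bf Step 1.} {\it We show that $f_*\OO(kH+jL)$ is a nef vector bundle for $k\ge1$ and $j\ge0$.}

Put $D=kH+jL$. Then
\[ D-(K+\Delta)=(k-\tfrac1N)H+(j+c)L \]
is ample on fibres. So $f_*\OO(D)$ is locally free and commutes with base change.

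Let $f\colon X\to C$ be the family over a smooth projective curve mapping to $\mathcal Z$, and let $F$ be a fibre. A finite cover of $C$ lifts to one of the varieties $T'$ above, so $L$ is nef on $X$ by Theorem \ref{thm:red}. Choose $\theta\ge0$ with $H+\theta F$ nef.

Suppose that $f_*\OO(D)$ has a quotient line bundle $M$ with $\deg M<-(k-\frac1N)\theta$. Then $D-f^*M-(K_{X/C}+\Delta)$ is ample, so
\[ H^1(C,f_*\OO(D)\otimes M^{-1}\otimes\omega_C)=0. \]
This group surjects onto $H^1(C,\omega_C)\ne0$, a contradiction. Hence every quotient line bundle has degree at least $-(k-\frac1N)\theta$. The same holds after a finite base change, with $\theta$ multiplied by its degree.

Take $D=H$. Since $H$ is relatively globally generated, it follows that $H+(1-\frac1N)\theta F$ is nef. Iterating, we see that $H$ is nef. So we may take $\theta=0$, which proves the claim.

\medskip
{\bf Step 2.} {\it We apply the ampleness lemma.}

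Let $W_1=f_*\OO(H)$ and $W_2=f_*\OO(2H+L)$. The expression $[g,g']=g\,\partial g'-g'\partial g$ is independent of the local trivialisation of $\OO(H)$, so it defines a map $\wedge^2W_1\to W_2$. For $a\gg0$, multiplication gives surjections of vector bundles
\begin{gather*}
\Sym^{a+2}W_1\to f_*\OO_X((a+2)H),\qquad \Sym^{a+2}W_1\to f_*\OO_\Delta((a+2)H),\\
\Sym^aW_1\otimes(\wedge^2W_1\oplus W_2)\to f_*\OO_X((a+2)H+L).
\end{gather*}
Let $W\to Q$ be their direct sum. By Step 1 the bundle $W$ is nef. Its structure group is $G=\mathrm{GL}(W_1)\times\mathrm{GL}(W_2)$.

At a point of $\mathcal Z$, the kernel of $W\to Q$ determines $\Delta\subset X\subset\PP(W_1)$ and the quotient $(\wedge^2W_1\oplus W_2)\otimes\OO_X\to\OO_X(2H+L)$. So it determines $L$ and $\partial$. An element of $G$ carrying one kernel to another therefore induces an isomorphism of stable triples. Suppose that this isomorphism is the identity. Then the element acts on $W_1$ by a scalar $\lambda$. It acts on $W_2$ by $\lambda^2$, because the brackets generate $\OO_X(2H+L)$ generically. So it acts on $W$ by a scalar.

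Pull back to a finite cover of $\mathcal Z$ by a scheme. The classifying map to the set of $G$-orbits in the Grassmannian has finite fibres, and its stabilisers are finite modulo scalars. Koll\'ar's ampleness lemma \cite[3.9]{Kol90} says that under these conditions, with $W$ nef, $\det Q$ is ample. A power of $\det Q$ descends to the coarse moduli space of $\mathcal Z$ and is ample there.
\end{proof}

\begin{corollary}\label{cor:num}
Fix $d,N,v$. Let $\mathcal U\subset\MM^{d,1}$ be the open substack where $X$ is normal, $NL$ and $N(K_X+\Delta)$ are Cartier, and $\vol(K_X+\Delta+(2d+1)NL)=v$. Then the reduced closure of $\mathcal U$ is proper and has a projective coarse moduli space.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:proj} it suffices to show that $\mathcal U$ is of finite type. The Cartier divisor $H=N(K_X+\Delta+(2d+1)NL)$ is ample by \cite[Proposition 2.4]{SSV}, and so is $2H-(K_X+\Delta)$. By effective base point freeness \cite{Fuj09}, vanishing and Castelnuovo--Mumford regularity, a fixed multiple $H'$ of $H$ is very ample without higher cohomology. Its degree is fixed, so the polarised varieties $(X,H')$ are bounded.

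Thus $K_X$ has bounded degree. The degrees of $\Delta$ and $L$ are non-negative, so they are bounded too. A non-zero bracket of two sections of $H'$ gives an effective divisor of bounded degree in $|2H'+L|$. Hence the sheaves $\OO_\Delta$ and $\OO_X(L)$ are bounded. So $\mathcal U$ is covered by finitely many of the open substacks in the proof of Theorem \ref{thm:stack}.
\end{proof}

\end{document}
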